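\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath}

\newcommand{\Oc}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\wt}{wt}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{coroC}{Corollary C}
\newtheorem*{theoD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\title[Stability of restrictions in degree linear in the rank]{Stability of restrictions to hypersurfaces\\ of degree linear in the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

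\begin{document}

\begin{abstract}
By the theorems of Mehta and Ramanathan, slope semi-stability and stability are preserved by restriction to a general hypersurface of large degree. We prove that, for a sheaf of rank $r$ on a normal projective variety of dimension $n$ in characteristic zero, degree $r-n+2$ is enough for semi-stability and degree $r+2$ is enough for stability. On surfaces, the first bound is optimal for every $r$ and the second is within one of the optimal bound.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic zero, and (semi-)stability always refers to slopes. Many questions on (semi-)stable sheaves are reduced to the case of curves through the restriction theorems of Mehta and Ramanathan \cite{MR82,MR84}. These theorems give no bound on the degree of the hypersurfaces to be used. Effective bounds are of two kinds. Those of Bogomolov \cite{Bo} and Langer \cite{La04} grow with the discriminant of the sheaf. Those of Flenner \cite{Fl} and of Balaji and Koll\'ar \cite{BK} involve the sheaf only through its rank $r$, but on surfaces they are quadratic in $r$.

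For special bundles much less is needed. Biswas, Chaput and Mourougane \cite{BCM} showed that the cotangent bundle of a compact irreducible Hermitian symmetric space is stable on every smooth non-linear divisor, except for plane conics. They expected small optimal bounds more generally, in line with a question of Balaji and Koll\'ar. This leads to the two questions studied here:
\begin{itemize}
\item Is there a bound which depends on the rank alone, and not on the variety?
\item If so, what is the best such bound?
\end{itemize}

Our setting is as follows. Let $X$ be a normal projective variety of dimension $n\geq2$, and let $|H|$ be a base point free linear system of ample divisors, possibly incomplete. For $m\geq1$, we write $|mH|$ for any linear system containing all sums of $m$ members of $|H|$, for instance the complete one. Slopes on $X$ and on its subvarieties are computed with $H$.

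\begin{theoA}[Theorem~\ref{theo:semistable} and Proposition~\ref{prop:example}]
Let $E$ be a semi-stable torsion-free sheaf of rank $r$ on $X$. If
$$m\geq r-n+2,$$
then the restriction of $E$ to a general member of $|mH|$ is semi-stable.

For surfaces the bound reads $m\geq r$, and it is optimal. For every $r\geq2$ there is a stable bundle $E_r$ of rank $r$ on $\PP^2$ which is not semi-stable on a general curve of any degree less than $r$.
\end{theoA}

The case $m=1$ is a theorem of Maruyama \cite{Ma}. Flenner's condition, for $H$ very ample, is
$$\frac1m\left[\binom{m+n}{n}-m-1\right]>H^n\cdot\max\left(\frac{r^2-1}{4},1\right).$$
On a surface it requires $m$ to be about $\frac12r^2H^2$. Balaji and Koll\'ar \cite{BK} left open the problem of removing the factor $H^2$, and Theorem~A solves it. For $n\geq4$, Flenner's bound remains the better one when $r$ is large compared with $H^n$.

\begin{theoB}[Theorem~\ref{theo:stable} and Proposition~\ref{prop:example}]
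Let $E$ be a stable torsion-free sheaf of rank $r$ on $X$. If
$$m\geq r+2,$$
then the restriction of $E$ to a general member of $|mH|$ is stable.

On the other hand, $E_r$ is not stable on a general plane curve of degree $r$.
\end{theoB}

The closest earlier result is \cite[Theorem 2]{BK}. It gives stability on a surface for $m\geq\frac12r^2+4$, in any characteristic, provided that $E$ is already semi-stable on a general member of $|H|$. Its authors predicted that a linear bound should hold. Theorem~B confirms this in characteristic zero, without the extra hypothesis. They also asked whether $m\geq4$ is always enough \cite[Question 4]{BK}; this is the question quoted in \cite{BCM}. The bundles $E_r$ show that the answer is no. The first of them is $E_2=\Omega_{\PP^2}(1)$, which accounts for the exceptional conics of \cite{BCM}. For surfaces, the only degree that we leave undecided is $m=r+1$ with $r\geq3$.

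Since the bounds do not involve $H^n$, they can be iterated at no cost. For example, Miyaoka's generic semi-positivity theorem takes the following uniform shape.

\begin{coroC}
Let $C$ be a general complete intersection curve of members of $|m_1H|,\ldots,|m_{n-1}H|$.
\begin{itemize}
\item If $E$ is torsion-free of rank $r$ and $m_i\geq r-n+i+1$ for all $i$, then the Harder--Narasimhan filtration of $E$ restricts to that of $E_{|C}$.
\item If $X$ is smooth and not uniruled, and $m_i\geq i+1$ for all $i$, then $\Omega_{X|C}$ is nef.
\end{itemize}
\end{coroC}

Both theorems come from a result on very special members of $|mH|$, namely the multiples of a single curve. The relevant notion of semi-stability is recalled in Section~\ref{sec:statement}.

\begin{theoD}[Theorem~\ref{theo:multiple}]
Let $E$ be a semi-stable torsion-free sheaf of rank $r$ on a normal projective surface. There is an integer $\ell$ with $1\leq\ell\leq r$ such that, for $m\geq\ell$ and $Y\in|H|$ general, the restriction of $E$ to the non-reduced curve $mY$ is semi-stable. If $m\geq\ell+1$, this restriction has at most $r+1-\ell$ Jordan--H\"older factors.
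\end{theoD}

The proof starts, like that of the Grauert--M\"ulich theorem, by differentiating with respect to the equation $z$ of $Y$. In place of the Harder--Narasimhan filtration of $E_{|Y}$ we use a transverse filtration of the kind introduced by Simpson \cite{Si}, and $\ell$ is its length. This filtration degenerates $E_{|mY}$ to a graded module. The derivations do not act on that module, since they do not preserve the ideal $(z^m)$. Our main observation is that, when $m\geq\ell$, they can be corrected in high degrees so that they do act. They then preserve the maximal destabilizing submodule, and semi-stability follows. In contrast with Flenner's proof, no divisibility property of degrees is used, which is why $H^2$ disappears.

For stability, we follow Balaji and Koll\'ar in restricting to unions of members of $|H|$ and in recording subbundles by their fibre at one point. We replace their dimension count in a Grassmannian by a linear bound on the number of general matrices needed to generate a matrix algebra (Proposition~\ref{prop:generation}). We need $\ell+1$ curves to apply Theorem~D, and then one more curve for each Jordan--H\"older factor. This makes at most $r+2$ curves.

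\section{Restriction to a multiple curve}\label{sec:multiple}

In this section $X$ is a surface, $d=H^2$, and $E$ is a semi-stable torsion-free sheaf of rank $r$ and slope $\mu=c_1(E)\cdot H/r$. Twists by $aH$ are denoted by $(a)$. All the curves that we consider avoid the finite set where $X$ is singular or $E$ is not locally free. For a coherent sheaf $A$ on a smooth member of $|H|$, we set
$$P(A)=\deg A-\mu\rk A.$$
This is additive in exact sequences, and $P(A(1))=P(A)+d\rk A$.

\subsection{The statement}\label{sec:statement}

A sheaf $F$ of dimension one has a Hilbert polynomial $\chi(F(a))=e(F)\,a+\chi(F)$, and its \emph{slope} is $\chi(F)/e(F)$. This defines (semi-)stability for vector bundles on any curve in $X$, even a reducible or non-reduced one. On a smooth curve it gives the usual notion. The \emph{length} of a semi-stable bundle is the number of its Jordan--H\"older factors. In flat families, semi-stability and stability are open \cite[Proposition 2.3.1]{HL}. The length is upper semi-continuous on the semi-stable locus, because relative flag Quot schemes are proper.

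Let $x_0,\ldots,x_q$ be a basis of the space of sections defining $|H|$. We set
$$K=k(t_0,\ldots,t_q),\qquad z=t_0x_0+\cdots+t_qx_q,\qquad Y=\{z=0\}\subset X_K.$$
By Bertini's theorem, the generic curve $Y$ is smooth and geometrically connected. We write $E_Y$ for the restriction of $E$ to it. By the openness properties above, Theorem~D follows from the next statement.

\begin{theorem}\label{theo:multiple}
There is an integer $\ell$ with $1\leq\ell\leq r$ such that, over the algebraic closure $\overline K$:
\begin{enumerate}
\item if $m\geq\ell$, then $E_{|mY}$ is semi-stable;
\item if $m\geq\ell+1$, then the length of $E_{|mY}$ is at most $r+1-\ell$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. Only the first item is needed for Theorem~A.

\subsection{Transverse filtrations}

The derivations $\partial_i=\partial/\partial t_i$ act on $E_K=E\otimes_kK$ and on its twists, and $\partial_iz=x_i$. The operators $x_i\partial_j-x_j\partial_i$ kill $z$. Hence they induce differential operators
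$$\nabla_{ij}:E_Y\to E_Y(1).$$

Here is a local description. Over an affine open subset of $X$ where $x_0\neq0$, we may replace the variable $t_0$ by $\zeta=z/x_0$. This identifies the function field of $Y$ with $k(X)(t_1,\ldots,t_q)$, and the formal completion of $E_K$ along $Y$ with $E_Y[[\zeta]]$. In these terms,
\begin{equation}\label{eq:local}
\partial_0=\frac{\partial}{\partial\zeta},\qquad
\partial_j=\frac{x_j}{x_0}\frac{\partial}{\partial\zeta}+\frac1{x_0}\nabla_{0j}\quad(j\geq1).
\end{equation}
The operator $x_0^{-1}\nabla_{0j}$ acts on the coefficients of a series in $\zeta$, as the derivation $\partial/\partial t_j$ of $k(X)(t_1,\ldots,t_q)$.

\begin{lemma}\label{lem:descent}
A subbundle $F\subset E_Y$ preserved by all the $\nabla_{ij}$ is the restriction of a saturated subsheaf of $E$. In particular $P(F)\leq0$.
\end{lemma}

\begin{proof}
The generic fibre of $F$ is preserved by $\partial/\partial t_1,\ldots,\partial/\partial t_q$. As the characteristic is zero, it is defined over $k(X)$. The corresponding saturated subsheaf of $E$ is a subbundle outside finitely many points of $X$, and $Y$ avoids these points.
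\end{proof}

\begin{definition}
A filtration $E_Y=F^0\supseteq F^1\supseteq\cdots\supseteq F^\ell=0$ by subbundles is \emph{transverse} if $\nabla_{ij}F^a\subset F^{a-1}(1)$ for all $i,j,a$. Here $F^a=E_Y$ for $a<0$ and $F^a=0$ for $a>\ell$. We then set
$$G^a=F^a/F^{a+1},\qquad G=\bigoplus_aG^a.$$
The $\nabla_{ij}$ induce $\Oc_Y$-linear maps $\theta_{ij}:G^a\to G^{a-1}(1)$. A \emph{$\theta$-subsheaf} of $G$ is a graded subsheaf preserved by all the $\theta_{ij}$.
\end{definition}

The next result is a version of a theorem of Simpson \cite[Theorem 2.5]{Si}; see \cite{LSZ,La14} for other versions. The modification used in the proof is his. We avoid iterating it by choosing an extremal filtration.

\begin{proposition}\label{prop:simpson}
There is a transverse filtration, with $1\leq\ell\leq r$, such that:
\begin{enumerate}
\item $P(F^a)>0$ for $1\leq a\leq\ell-1$;
\item $P(A)\leq0$ for every $\theta$-subsheaf $A$ of $G_{\overline K}$.
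\end{enumerate}
\end{proposition}

\begin{proof}
For a transverse filtration, set $\Phi(F^\bullet)=\sum_{a\geq1}P(F^a)$. If one deletes an intermediate step and renumbers, the filtration remains transverse. So we can delete all the intermediate steps with $P(F^a)\leq0$, and this does not decrease $\Phi$. The resulting filtration satisfies (1). It is strictly decreasing, because a repeated step would be preserved by the $\nabla_{ij}$, in contradiction with Lemma~\ref{lem:descent}. Thus its length is at most $r$.

On subbundles of $E_Y$, the function $P$ is bounded above and takes values in $\frac1r\mathbb Z$. It follows that $\Phi$ has a maximum, attained at a filtration $F^\bullet$ which satisfies (1) and has $\ell\leq r$.

Suppose that (2) fails. The largest $\theta$-subsheaf of maximal slope is unique, hence is defined over $K$. It is a subbundle $A=\bigoplus A^a$ with $P(A)>0$. Let $\widetilde F^0=E_Y$ and, for $a\geq0$, let $\widetilde F^{a+1}$ be the inverse image of $A^a$ in $F^a$. The filtration $\widetilde F^\bullet$ is transverse, since $\theta_{ij}A^a\subset A^{a-1}(1)$. But $\Phi(\widetilde F^\bullet)=\Phi(F^\bullet)+P(A)$, which contradicts maximality.
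\end{proof}

We fix such a filtration. Its length is the integer $\ell$ of Theorem~\ref{theo:multiple}.

\subsection{The graded module}

We extend the filtration to a neighbourhood of $Y$. Let $\Lambda^b\subset E_K$ be the sheaf of sections $e$ such that
$$(\partial_{i_1}\cdots\partial_{i_s}e)_{|Y}\in F^{b-s}\qquad\text{for all }s\geq0\text{ and all }i_1,\ldots,i_s.$$
By the Leibniz rule, the $\Lambda^b$ form a decreasing filtration by $\Oc_{X_K}$-submodules, with
$$\Lambda^b=E_K\ \text{ for }b\leq0,\qquad z\Lambda^{b-1}(-1)\subset\Lambda^b,\qquad\partial_i\Lambda^b\subset\Lambda^{b-1}.$$
So $M_b=\Lambda^b/\Lambda^{b+1}$ is an $\Oc_Y$-module, which vanishes for $b<0$. We set $M=\bigoplus_bM_b$, and we write $z^mM$ for the image of $M(-m)$ under $z^m$.

\begin{lemma}\label{lem:module}
\begin{enumerate}
\item The map $z:M_{b-1}(-1)\to M_b$ is injective with cokernel $G^b$. In particular the $M_b$ are vector bundles, and this map is an isomorphism for $b\geq\ell$.
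\item The maps $\partial_i:M_b\to M_{b-1}$ are $\Oc_Y$-linear, commute with each other, and satisfy $\partial_iz-z\partial_i=x_i$.
\item The operator $x_i\partial_j-x_j\partial_i$ commutes with $z$ and induces $\theta_{ij}$ on $M/zM=G$.
\item The filtration $\Lambda^\bullet$ induces a finite filtration of $E_{|mY}$, with associated graded sheaf $M/z^mM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally, and up to renumbering the $x_i$, we can use \eqref{eq:local}. We claim that
\begin{equation}\label{eq:lambda}
\sum_s\zeta^se_s\in\Lambda^b\iff e_s\in F^{b-s}\text{ for all }s.
\end{equation}
Applying $\partial_0^s$ shows that the condition on the right is necessary. By \eqref{eq:local} and transversality, each $\partial_i$ sends a series satisfying it for $b$ to a series satisfying it for $b-1$. So it is also sufficient.

Thus $M_b$ is locally $\bigoplus_{s\geq0}\zeta^sG^{b-s}$, and (1) and (4) follow from \eqref{eq:lambda}. If $f$ is a function and $e\in\Lambda^b$, then $\partial_i(fe)-f\partial_ie=(\partial_if)e$ lies in $\Lambda^b$. This proves linearity. The remaining assertions follow from $\partial_iz=x_i$ and the definition of $\theta_{ij}$.
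\end{proof}

All these structures are now $K$-linear, and we extend scalars to $\overline K$ for the rest of the section. By a \emph{submodule} of $M/z^mM$ we mean a graded $\Oc_Y$-submodule $\cG$ with $z\cG(-1)\subset\cG$. We set
$$f_m(\cG)=P(\cG)+\frac{(m-1)d}{2}\rk\cG.$$
The sheaf $M/z^mM$ is an iterated extension of $G,G(-1),\ldots,G(1-m)$, so $f_m(M/z^mM)=0$.

By Lemma~\ref{lem:module}(4), a non-zero subsheaf $F$ of $E_{|mY}$ gives a submodule $\cG$ with the same Hilbert polynomial. By Riemann--Roch on $Y$,
\begin{equation}\label{eq:slope}
\text{slope}(F)-\text{slope}(E_{|mY})=\frac{f_m(\cG)}{d\rk\cG}.
\end{equation}

\subsection{The semi-stability inequality}

In view of \eqref{eq:slope}, we have to prove the following.

\begin{proposition}[First part of Theorem~\ref{theo:multiple}]\label{prop:key}
If $m\geq\ell$, then $f_m(\cG)\leq0$ for every submodule $\cG$ of $M/z^mM$.
\end{proposition}

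\begin{proof}
Set $N=M/z^mM$. It is enough to treat the largest submodule $\cG$ for which $f_m/\rk$ is maximal. Then $N/\cG$ is torsion-free and its non-zero submodules have smaller slope than $\cG$, whereas the non-zero quotient modules of $\cG$ have slope at least that of $\cG$. Consequently:
\begin{equation}\label{eq:hom}
\text{every homogeneous $\Oc_Y$-linear map $\cG\to N/\cG$ commuting with $z$ is zero.}
\end{equation}

Since $m\geq\ell$, Lemma~\ref{lem:module}(1) provides an inverse $z^{-1}:M_b\to M_{b-1}(-1)$ for every $b\geq m$. We define $\Oc_Y$-linear maps $T_i:M_b\to M_{b-1}$ by
$$T_i=\begin{cases}\partial_i&\text{if }b<m,\\ \partial_i-m\,x_i\,z^{-1}&\text{if }b\geq m.\end{cases}$$
The submodule $z^mM$ lies in degrees at least $m$. Hence
$$T_i(z^me)=m\,x_iz^{m-1}e+z^m\partial_ie-m\,x_iz^{m-1}e=z^m\partial_ie,$$
and $T_i$ acts on $N$. Moreover, on $M_b(-1)$ we have
$$T_iz-zT_i=\begin{cases}x_i&\text{if }b\neq m-1,\\(1-m)\,x_i&\text{if }b=m-1.\end{cases}$$
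As $\cG$ is graded, this commutator sends $\cG(-1)$ into $\cG$. So the map $\cG\to N/\cG$ induced by $T_i$ commutes with $z$. By \eqref{eq:hom}, we get $T_i\cG\subset\cG$. Therefore $\cG$ is preserved by the operators
$$x_iT_j-x_jT_i=x_i\partial_j-x_j\partial_i.$$

For $0\leq s\leq m-1$, write the image of $\cG\cap z^sN$ in $z^sN/z^{s+1}N=G(-s)$ as $A_s(-s)$. By Lemma~\ref{lem:module}(3), each $A_s$ is a $\theta$-subsheaf of $G$, so that $P(A_s)\leq0$. Since $\cG$ is preserved by $z$, we have $A_0\subset A_1\subset\cdots\subset A_{m-1}$. Thus both sums in
$$f_m(\cG)=\sum_{s=0}^{m-1}P(A_s)+d\sum_{s=0}^{m-1}\Bigl(\frac{m-1}{2}-s\Bigr)\rk A_s$$
are non-positive.
\end{proof}

\subsection{The case of equality}

Set $W=M_{\ell-1}(\ell-1)$, a bundle of rank $r$. By means of $z$, we regard the bundles $W_b=M_b(b)$ as an increasing filtration of $W$, with $W_b=0$ for $b<0$ and $W_b=W$ for $b\geq\ell-1$. For a subbundle $A\subset W$, we set
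$$\wt(A)=\sum_{b\geq0}b\,\rk\frac{A\cap W_b}{A\cap W_{b-1}}=\sum_{c\geq0}\rk\frac{A}{A\cap W_c},\qquad\delta(A)=P(A)-d\wt(A).$$

\begin{lemma}\label{lem:cone}
Let $A_1\subset\cdots\subset A_\lambda$ be subbundles of $W$. Then there are $\theta$-subsheaves $A'_1\subset\cdots\subset A'_\lambda$ of $G$ with $\rk A'_i=\rk A_i$ and $P(A'_i)\geq\delta(A_i)$. In particular $\delta\leq0$.
\end{lemma}

\begin{proof}
Let $R=\bigoplus_{j\geq0}H^0(Y,\Oc_Y(j))$, and let $X_0=\operatorname{Proj}R[z]$ be the projective cone over $Y$, where $z$ is now a variable of degree one. It is a normal surface containing $Y=\{z=0\}$ as an ample Cartier divisor. The complement of the vertex is the relative spectrum of $\bigoplus_s\Oc_Y(-s)z^s$, and $M$ defines a vector bundle of rank $r$ on it. Let $E_0$ be its reflexive extension to $X_0$, so that $E_{0|Y}=G$.

The connected solvable group $\Gamma=\mathbb G_a^{q+1}\rtimes\mathbb G_m$ acts on $X_0$ by the substitutions $z\mapsto uz+\sum c_ix_i$. This action lifts to $E_0$. Indeed, $\mathbb G_m$ acts on $M$ through the grading, and by Lemma~\ref{lem:module}(2) the translations act through the operators $\exp(\sum c_i\partial_i)$.

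A subbundle $A\subset W$ defines the submodule $\bigoplus_b(A\cap W_b)(-b)$ of $M$, hence a subsheaf $\widetilde A\subset E_0$ of the same rank. We have
$$\widetilde A_{|Y}=\bigoplus_b\frac{A\cap W_b}{A\cap W_{b-1}}(-b),\qquad\text{so}\qquad P(\widetilde A_{|Y})=\delta(A).$$
The chain $(\widetilde A_i)$ is a point of a projective flag Quot scheme on which $\Gamma$ acts. By Borel's fixed point theorem, there is a $\Gamma$-invariant chain with the same Hilbert polynomials. We saturate it in $E_0$. This preserves ranks and invariance, and does not decrease the degrees on $Y$. The members of the new chain correspond to graded submodules of $M$ which are preserved by the $\partial_i$ and have torsion-free quotients. By Lemma~\ref{lem:module}(3), their restrictions to $Y$ are $\theta$-subsheaves $A'_i$ of $G$, as required. The last assertion follows from Proposition~\ref{prop:simpson}(2).
\end{proof}

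\begin{lemma}\label{lem:middle}
Let $m\geq\ell+1$, and let $\cG$ be a submodule of $M/z^mM$ with $f_m(\cG)=0$. Then $A=\cG_{m-1}(m-1)$ is a subbundle of $W$ with $\delta(A)=0$ and $\rk\cG=m\rk A$.
\end{lemma}

\begin{proof}
Submodules of $M/z^mM$ correspond to increasing sequences $(L_b)_{b\geq0}$ of subsheaves of $W$ with $W_{b-m}\subset L_b\subset W_b$, through $\cG_b=(L_b/W_{b-m})(-b)$. In these terms,
\begin{equation}\label{eq:fm}
f_m(\cG)=\sum_b\left[P(L_b/W_{b-m})+d\Bigl(\frac{m-1}{2}-b\Bigr)\rk(L_b/W_{b-m})\right].
\end{equation}
Our $\cG$ is saturated, by Proposition~\ref{prop:key}, so $A=L_{m-1}$ is a subbundle. Set
$$s=\rk A,\qquad\alpha=\sum_{b\leq m-2}\rk L_b,\qquad\gamma=\sum_{c\geq0}\rk(L_{m+c}/W_c).$$

If we repeat the term $A$ in the sequence $(L_b)$, we get a submodule $\cG^+$ of $M/z^{m+1}M$. If we delete it, we get a submodule $\cG^-$ of $M/z^{m-1}M$. Under these operations, the coefficient $\frac{m-1}{2}-b$ in \eqref{eq:fm} changes by $\pm\frac12$ for the terms before $A$, and by $\mp\frac12$ for the terms after $A$. The total contribution of $A$ is doubled for $\cG^+$ and disappears for $\cG^-$. Hence
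$$f_{m\pm1}(\cG^\pm)=f_m(\cG)\pm\Bigl[P(A)-\frac d2\bigl((m-1)s-\alpha+\gamma\bigr)\Bigr].$$
Since $m-1\geq\ell$, Proposition~\ref{prop:key} applies to both $\cG^+$ and $\cG^-$. So the bracket vanishes.

Now $L_b\subset A\cap W_b$ for $b\leq m-2$, and $L_{m+c}\supset A+W_c$ for $c\geq0$. These inclusions give
$$\alpha\leq(m-1)s-\wt(A),\qquad\gamma\geq\wt(A).$$
Therefore $P(A)\geq d\wt(A)$. As $\delta(A)\leq0$ by Lemma~\ref{lem:cone}, all these inequalities are equalities. Thus $\delta(A)=0$ and $\rk\cG=\alpha+s+\gamma=ms$.
\end{proof}

\begin{proposition}[Second part of Theorem~\ref{theo:multiple}]
If $m\geq\ell+1$, the length $\lambda$ of $E_{|mY}$ satisfies $\lambda\leq r+1-\ell$.
\end{proposition}

\begin{proof}
By \eqref{eq:slope}, a Jordan--H\"older filtration gives a chain of $\lambda$ non-zero submodules of $M/z^mM$ with $f_m=0$ and with distinct ranks. Lemmas~\ref{lem:middle} and~\ref{lem:cone} turn it into a chain of $\lambda$ non-zero $\theta$-subsheaves of $G$ with $P=0$ and with distinct ranks. We refine the latter to a maximal such chain, and call its successive quotients $B_1,\ldots,B_{\lambda'}$. They are graded vector bundles, and $\lambda'\geq\lambda$.

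The degrees $a$ with $B_i^a\neq0$ form an interval. Otherwise $B_i$ would be the direct sum of two non-zero graded subbundles preserved by the $\theta_{ij}$. Both would have $P\leq0$, hence $P=0$, and the chain would not be maximal.

Say that $B_i$ \emph{crosses} $a$ if $B_i^{a-1}$ and $B_i^a$ are both non-zero. Then $B_i$ crosses at most $\rk B_i-1$ integers. If no $B_i$ crosses $a$, then each $B_i^{\geq a}$ is $0$ or $B_i$, and
$$P(F^a)=\sum_iP(B_i^{\geq a})=0.$$
By Proposition~\ref{prop:simpson}(1), each of the integers $1,\ldots,\ell-1$ is therefore crossed. We conclude that
$$\ell-1\leq\sum_i(\rk B_i-1)=r-\lambda'\leq r-\lambda.\qedhere$$
\end{proof}

\section{Restrictions of semi-stable sheaves}

We return to a variety $X$ of dimension $n\geq2$. Recall that a general member $D$ of $|mH|$ is a normal variety. Moreover, a given exact sequence of torsion-free sheaves on $X$ restricts to an exact sequence of torsion-free sheaves on a general $D$; see \cite[Section 1.1]{HL}. The traces of $|H|$ and $|mH|$ on $D$ satisfy the conventions of the introduction.

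\begin{theorem}\label{theo:semistable}
Let $E$ be a semi-stable torsion-free sheaf of rank $r$ on $X$, and let $m\geq\max(1,r-n+2)$. Then $E_{|D}$ is semi-stable for a general $D\in|mH|$.
\end{theorem}

\begin{proof}
If $n=2$, then $mY$ is a $\overline K$-point of $|mH|$ and $m\geq r\geq\ell$. We conclude by Theorem~\ref{theo:multiple}(1) and openness.

For $n\geq3$ we argue by induction on $n$. We compare two hypersurfaces along their intersection, in the spirit of \cite{Ma,MR82}. Let $D$ and $D'$ be two independent generic members of $|mH|$, whose equations have coefficients $s_0,\ldots,s_p$ and $s'_0,\ldots,s'_p$. Set $s=(s_1,\ldots,s_p)$ and $s'=(s'_1,\ldots,s'_p)$. Eliminating $s_0$ and $s'_0$, we see that $D$, $D'$ and $D\cap D'$ have function fields $k(X)(s)$, $k(X)(s')$ and $k(X)(s,s')$.

Suppose that $E_{|D}$ is not semi-stable. Its Harder--Narasimhan factors have rank at most $r-1$, and
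$$m\geq(r-1)-(n-1)+2.$$
By induction, they remain semi-stable on $D\cap D'$. So the Harder--Narasimhan filtration of $E_{|D\cap D'}$ is the restriction of that of $E_{|D}$. By symmetry, it is also the restriction of that of $E_{|D'}$.

The generic fibre of its first step is thus defined over both $k(X)(s)$ and $k(X)(s')$, hence over their intersection $k(X)$. It defines a saturated subsheaf of $E$ whose restriction to $D$ is the maximal destabilizing subsheaf of $E_{|D}$. This contradicts the semi-stability of $E$.
\end{proof}

\begin{proof}[Proof of Corollary C]
We apply Theorem~\ref{theo:semistable} repeatedly to the Harder--Narasimhan factors of $E$. At the $i$-th step the ambient variety has dimension $n-i+1$, and this gives the first item.

If $X$ is smooth and not uniruled, all the Harder--Narasimhan factors of $\Omega_X$ have non-negative slope \cite[Corollary 8.6]{Mi}. By the first item with $r=n$, the bundle $\Omega_{X|C}$ is an iterated extension of semi-stable bundles of non-negative degree. In characteristic zero, such a bundle on a curve is nef.
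\end{proof}

\section{Restrictions of stable sheaves}

\subsection{General generators of a matrix algebra}

A generating subset of the algebra of $r\times r$ matrices can have $2r-1$ elements, none of which is redundant \cite{BF}. We show that $r$ elements are enough when they can be chosen in an irreducible variety. We need a relative version of this fact. All subalgebras contain the identity.

\begin{proposition}\label{prop:generation}
Let $V$ be a finite-dimensional vector space, let $\cA\subset\End V$ be a subalgebra, and let $\lambda$ be the length of $V$ as an $\cA$-module. Let $Z\subset\End V$ be an irreducible subvariety such that $\cA$ and $Z$ generate $\End V$. Then $\cA$ and $\lambda$ general points of $Z$ generate $\End V$.
\end{proposition}

Generation is an open condition, so it is enough to find one suitable tuple of at most $\lambda$ points. We keep the notation of the proposition in the next two lemmas. The first uses the idea of Norton's irreducibility criterion (see \cite{HR}).

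\begin{lemma}\label{lem:norton}
If some composition factor of the $\cA$-module $V$ has multiplicity one, then $\lambda-1$ points are enough.
\end{lemma}

\begin{proof}
Let $T$ be this factor. Take an idempotent of rank one in the factor $\End T$ of the semi-simple quotient of $\cA$, and lift it to an idempotent of $\cA$. The lift has rank one on $V$, so it can be written $v\otimes w$ with $v\in V$ and $w\in V^*$.

Let $\cA'\supset\cA$ be a subalgebra. If $\cA'v\neq V$, then $\cA'v$ is not preserved by $Z$, so adding a general point of $Z$ to $\cA'$ enlarges it. The same holds for $w\cA'\subset V^*$. As $Z$ is irreducible, one point serves both purposes. These subspaces are non-zero $\cA$-modules, so after $\lambda-1$ steps we have $\cA'v=V$ and $w\cA'=V^*$. Then $\cA'$ contains $\cA'v\otimes w\cA'=\End V$.
\end{proof}

Call a tuple of points of $Z$ \emph{triangular} if $V$ still has length $\lambda$ over the algebra generated by $\cA$ and the tuple. Equivalently, all the composition factors over this algebra are simple over $\cA$. This is a closed condition, because flag varieties are proper.

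\begin{lemma}\label{lem:stall}
Assume that all $j$-tuples are triangular. Let $b_0,\ldots,b_j$ be general points of $Z$, and let $Q$ be a composition factor of $V$ over $\cA'=\langle\cA,b_0,\ldots,b_j\rangle$. If the length $s$ of $Q$ over $\cA$ is at least $2$, then $s\geq j+1$.
\end{lemma}

\begin{proof}
We may assume $j\geq2$, so that all pairs are triangular.

\textsl{First step: labelling the factors.}
Let $T_1,\ldots,T_\lambda$ be the composition factors of $V$ over $\cA$, where isomorphic factors are identified. After replacing $Z$ by an irreducible variety $Z'$ which is generically finite over it, there are morphisms $\chi_\alpha:Z'\to\End T_\alpha$ with the following property. The composition factors of $V$ over $\langle\cA,b\rangle$ are the $T_\alpha$, with $b$ acting as $\chi_\alpha(b)$. We call the pair $(T_\alpha,\chi_\alpha)$ a \emph{label}. For general $b$, distinct labels give non-isomorphic modules.

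Let $(b,b')$ be a general pair. The composition factors over $\langle\cA,b,b'\rangle$ are the $T_\alpha$, with $b$ and $b'$ acting as $\chi_\alpha(b)$ and $\chi_{\sigma\alpha}(b')$, for some permutation $\sigma$ such that $T_{\sigma\alpha}=T_\alpha$. So for all $a\in\cA$ we have an identity of polynomials in $y$:
$$\det\nolimits_V\bigl(y-a(b-b')\bigr)=\prod_\alpha\det\nolimits_{T_\alpha}\bigl(y-a(\chi_\alpha(b)-\chi_{\sigma\alpha}(b'))\bigr).$$
There are finitely many permutations and the pair is general, so this identity holds on the whole of $Z'\times Z'$. Setting $b'=b$, we find that $a(\chi_\alpha(b)-\chi_{\sigma\alpha}(b))$ is nilpotent for all $a$. Since $\cA$ surjects onto $\End T_\alpha$, this forces $\chi_\alpha=\chi_{\sigma\alpha}$.

Thus each composition factor for a general pair has the same label with respect to both members. In particular, the number $n_L$ of composition factors with label $L$ in the $\langle\cA,b_h\rangle$-module $Q$ does not depend on $h$. We have $\sum_Ln_L=s$.

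\textsl{Second step: counting submodules.}
For each $i$, choose a simple submodule $U_i\subset Q$ over the algebra generated by $\cA$ and the $b_h$ with $h\neq i$. Since $j$-tuples are triangular, $U_i$ is simple over $\cA$. By the first step, it has the same label $L(i)$ with respect to all these $b_h$.

We claim that the $U_i$ with a given label $L=(T,\chi)$ are in direct sum. Otherwise one of them, say $U_i$, is contained in the sum $U$ of the others. Choose $a\in\cA$ acting on $T$ as $\chi(b_i)$. Then $b_i$ and $a$ agree on each of the other summands, hence on $U$. So $b_i$ preserves $U_i$, and $U_i$ is an $\cA'$-submodule of $Q$. This is impossible, because $Q$ is simple over $\cA'$ and $s\geq2$.

If all the $L(i)$ are equal, the claim gives $s\geq j+1$. If not, fix a label $L$ and choose $h$ with $L(h)\neq L$. The direct sum of the $U_i$ with label $L$ is preserved by $b_h$, so $n_L\geq\#\{i\mid L(i)=L\}$. Summing over $L$ again gives $s\geq j+1$.
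\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generation}]
We use induction on $\lambda$. The case $\lambda=1$ is Burnside's theorem. For $\lambda\geq2$, let $j\geq0$ be the largest integer such that all $j$-tuples are triangular. It exists because $\cA$ and finitely many points of $Z$ generate $\End V$.

A general $(j+1)$-tuple is not triangular. Let $\cA'$ be the algebra that it generates together with $\cA$, and let $\lambda'$ be the length of $V$ over $\cA'$. By Lemma~\ref{lem:stall}, some composition factor $Q$ over $\cA'$ has length $s\geq\max(2,j+1)$ over $\cA$.

If $Q$ has multiplicity one, then $\lambda'\leq\lambda-(s-1)\leq\lambda-j$. By Lemma~\ref{lem:norton} applied to $\cA'$, we need at most $(j+1)+(\lambda'-1)\leq\lambda$ points in all.

If $Q$ has multiplicity at least two, then $\lambda'\leq\lambda-2(s-1)\leq\lambda-s\leq\lambda-j-1$. By induction, we need at most $(j+1)+\lambda'\leq\lambda$ points in all.
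\end{proof}

\subsection{Nodal curves}\label{sec:nodal}

In this subsection and the next one, $X$ is a surface and we use the notation of Section~\ref{sec:multiple}. The results of this subsection hold over any algebraically closed extension of $k$.

Let $C_I=\bigcup_{i\in I}C_i$ be a nodal union of smooth members of $|H|$. Any two components meet in $d$ points. Subbundles $F_i\subset E_{|C_i}$ define a subsheaf $F\subset E_{|C_I}$, formed by the sections which lie in $F_i$ on each $C_i$. Every subsheaf has finite colength in one of this form. At a node $p\in C_i\cap C_j$, we set
$$\kappa_p=\frac12\Bigl[\dim\bigl(F_i(p)+F_j(p)\bigr)-\dim\bigl(F_i(p)\cap F_j(p)\bigr)\Bigr]\geq0.$$
The exact sequence $0\to F\to\bigoplus_iF_i\to\bigoplus_p(F_i(p)+F_j(p))\to0$ gives
$$\chi(F)-e(F)\cdot\text{slope}(E_{|C_I})=\varepsilon_I(F):=\sum_{i\in I}P(F_i)-\sum_p\kappa_p.$$
So $E_{|C_I}$ is semi-stable if and only if $\varepsilon_I\leq0$.

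\begin{definition}
The curve $C_I$ is \emph{good} if $\#I\geq\ell+1$ and $E_{|C_J}$ is semi-stable for every $J\subset I$ with $\#J\geq\ell$. A subbundle of $E^{\oplus a}_{|C_I}$ is \emph{balanced} if its restriction to each component has $P=0$.
\end{definition}

A general union of $m\geq\ell+1$ members of $|H|$ is good. Indeed, the tuple $(Y,\ldots,Y)$ is a $\overline K$-point of the irreducible variety $|H|^m$, so this follows from Theorem~\ref{theo:multiple}(1) and openness. In the same way, Theorem~\ref{theo:multiple}(2) shows that $E$ has length at most $r+1-\ell$ on such a general union.

\begin{lemma}\label{lem:balanced}
On a good curve $C_I$, the non-zero subsheaves of $E^{\oplus a}_{|C_I}$ with the same slope as $E_{|C_I}$ are exactly the non-zero balanced subbundles.
\end{lemma}

\begin{proof}
A balanced subbundle has $\varepsilon_I=0$. Conversely, a subsheaf $F$ with the same slope is saturated, so it is of the above form, and $\varepsilon_I(F)=0$. Set $m=\#I$. Counting how often each component and each node occur, we get
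$$0\geq\sum_{i\in I}\varepsilon_{I\setminus\{i\}}(F)=(m-1)\,\varepsilon_I(F)+\sum_p\kappa_p=\sum_p\kappa_p.$$
So all the $\kappa_p$ vanish, and $F$ is a subbundle. Each term $\varepsilon_{I\setminus\{i\}}(F)=-P(F_i)$ vanishes as well.
\end{proof}

Fix a smooth point $x$ of a good curve $C_I$, and let $V=E(x)$ be the fibre. The next lemma is a standard Tannakian construction; compare \cite[Section 2]{DM}.

\begin{lemma}\label{lem:tannaka}
There is a canonical linear subspace $B_I\subset\End V$ such that a subspace $U\subset V$ is the fibre of a balanced subbundle of $E_{|C_I}$ if and only if $B_IU\subset U$. This subbundle is then unique.
\end{lemma}

\begin{proof}
Semi-stable sheaves of a given slope form an abelian category. By Lemma~\ref{lem:balanced}, balanced subbundles are therefore closed under sums, intersections, and images by maps between powers of $E_{|C_I}$. All the sheaves involved are subbundles, so these operations commute with taking the fibre at $x$. In particular a balanced subbundle is determined by its fibre.

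Let $\cP$ be the smallest balanced subbundle of $V^*\otimes E_{|C_I}$ whose fibre contains the identity of $V$, and set $B_I=\cP(x)$. If $U=F(x)$ with $F$ balanced, then $U^\perp\otimes E+V^*\otimes F$ is balanced and its fibre contains the identity. So it contains $\cP$, and $B_IU\subset U$. Conversely, if $B_IU\subset U$, the image of the evaluation map $U\otimes\cP\to E_{|C_I}$ is balanced, with fibre $B_IU=U$.
\end{proof}

\subsection{The case of surfaces}

We first show that a balanced subbundle which extends to one more generic curve comes from $X$.

\begin{lemma}\label{lem:extend}
Let $C_S$ be a union of $\ell+1$ members of $|H|$ defined over $k$, and assume that $C_S\cup Y$ is good. Let $F$ be a balanced subbundle of $E_{|C_S\cup Y}$ which is defined over $K$, and whose restriction to $C_S$ is defined over $k$. If $0<\rk F<r$, then $E$ is not stable.
\end{lemma}

\begin{proof}
The $\nabla_{ij}$ induce $\Oc_Y$-linear maps $\psi_{ij}:F_Y\to(E_Y/F_Y)(1)$. Since $P(F_Y)=0$, Lemma~\ref{lem:descent} reduces us to showing that they vanish.

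Let $p$ be a point of $Y\cap C_h$, with $h\in S$. It lies over the generic point $\eta$ of $C_h$. Let $\varpi\in\Oc_{X,\eta}$ be an equation of $C_h$. As $F_{|C_h}$ is defined over $k$, the bundle $F_Y$ has a basis near $p$ whose elements have the form $f+\varpi g$, with $f$ in the stalk $E_\eta$. Both $f$ and $\varpi$ are killed by $\nabla_{ij}$, so $\nabla_{ij}(f+\varpi g)=\varpi\nabla_{ij}g$. Hence $\psi_{ij}$ vanishes along the divisor $Y\cap C_S$, and it factors through a map
$$F_Y\to(E_Y/F_Y)(-\ell).$$

Consider the union of $Y$ and of $\ell-1$ components of $C_S$. The restriction of $E$ to it is semi-stable, and it has $(\ell-1)d$ nodes on $Y$. We apply the inequality $\varepsilon\leq0$ to $F$, after replacing $F_Y$ by a subbundle $F'\subset F_Y$ or by a subbundle $F''\supset F_Y$. This gives
$$P(F_Y/F')\geq-\frac{(\ell-1)d}{2}\rk(F_Y/F'),\qquad P(F''/F_Y)\leq\frac{(\ell-1)d}{2}\rk(F''/F_Y).$$
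If the above map had a non-zero image $Q$, we would get
$$-\frac{(\ell-1)d}{2}\leq\frac{P(Q)}{\rk Q}\leq\frac{(\ell-1)d}{2}-\ell d,$$
which is absurd.
\end{proof}

\begin{proposition}\label{prop:polygon}
If $E$ is stable and $m\geq r+2$, then $E$ is stable on a general union of $m$ members of $|H|$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:balanced}, we have to show that the only balanced subbundles are $0$ and $E$. A balanced subbundle remains balanced on a smaller union, so we may assume $m=r+2$.

Set $\lambda=r+1-\ell$. Let $C_S$ be a general union of $\ell+1$ members of $|H|$ defined over $k$. Let $x$ be a smooth $k$-point of $C_S$, and set $V=E(x)$. Let $\Omega$ be an algebraically closed field of infinite transcendence degree over $k$, and let $Y_1=Y,Y_2,\ldots,Y_\lambda$ be independent generic members of $|H|$ over $\Omega$. The curve
$$C=C_S\cup Y_1\cup\cdots\cup Y_\lambda$$
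is good and has $r+2$ components. By openness, it is enough to treat this curve.

We apply Lemma~\ref{lem:tannaka} over $\Omega$ to $C_S$ and to $C_S\cup Y$. The resulting subspaces are canonical. Hence $B_S$ is invariant under $\operatorname{Aut}(\Omega/k)$ and is defined over $k$, and likewise $B_{S\cup Y}$ is defined over $K=k(t)$. Let $\cA\subset\End V$ be the algebra generated by $B_S$. The length of $V$ over $\cA$ is the length of $E_{|C_S}$, which is at most $\lambda$. Let $(\beta_a(t))$ be a basis of $B_{S\cup Y}$, and let $Z\subset\End V$ be the closure of the image of the rational map
$$(t,c)\mapsto\sum_ac_a\beta_a(t).$$
It is an irreducible variety over $k$.

We claim that $\cA$ and $Z$ generate $\End V$. If not, by Burnside's theorem, they preserve a $k$-subspace $U$ different from $0$ and $V$. Then $U$ is the fibre of a balanced subbundle on $C_S\cup Y$. By uniqueness, this subbundle is defined over $K$ and its restriction to $C_S$ is defined over $k$. Lemma~\ref{lem:extend} then contradicts the stability of $E$.

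Now choose independent generic elements $b_i\in B_{S\cup Y_i}$. The tuple $(b_1,\ldots,b_\lambda)$ is a generic point of $Z^\lambda$. By Proposition~\ref{prop:generation}, it generates $\End V_\Omega$ together with $\cA$. The fibre of a balanced subbundle of $E_{|C}$ is preserved by $\cA$ and by all the $b_i$. It is therefore $0$ or $V_\Omega$.
\end{proof}

\subsection{The general case}

\begin{theorem}\label{theo:stable}
Let $E$ be a stable torsion-free sheaf of rank $r$ on a normal projective variety $X$ of dimension $n\geq2$, and let $m\geq r+2$. Then $E_{|D}$ is stable for a general $D\in|mH|$.
\end{theorem}

\begin{proof}
For $n=2$, this follows from Proposition~\ref{prop:polygon} and the openness of stability.

Let $n\geq3$. We may replace $E$ by its reflexive hull. We use the non-effective restriction theorem: a stable reflexive sheaf remains stable on a general member of the complete system $|aH|$ for $a\gg0$. This is due to Mehta and Ramanathan \cite{MR84}; for normal varieties, see \cite[Theorem 5.7]{La26}. It gives general hypersurfaces $D_1,\ldots,D_{n-2}$ of large degrees such that $E$ is stable on the normal surface $D_1\cap\cdots\cap D_{n-2}$.

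The bound for surfaces does not depend on their degree. So $E$ is stable on the smooth curve $D\cap D_1\cap\cdots\cap D_{n-2}$ for a general $D\in|mH|$. By openness, this holds for a general tuple $(D,D_1,\ldots,D_{n-2})$. If $D$ is general, a subsheaf contradicting the stability of $E_{|D}$ would restrict to one contradicting stability on a general such curve in $D$. Thus $E_{|D}$ is stable.
\end{proof}

\section{Optimality of the bounds}

The extremal examples are elementary transforms of trivial bundles. Let $\Pi\subset\PP^n$ be a hyperplane, let $e\geq1$, and set $U=H^0(\Pi,\Oc_\Pi(e))$. We define a vector bundle $E$, of degree $-1$ and rank $r=\binom{e+n-1}{n-1}$, by the exact sequence
$$0\to E\to U\otimes\Oc_{\PP^n}\to\Oc_\Pi(e)\to0.$$
For $e=1$ it is $\Omega_{\PP^n}(1)$. For $n=2$ we have $r=e+1$, and $E$ is the bundle $E_r$ of the introduction.

\begin{proposition}\label{prop:example}
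\begin{enumerate}
\item The bundle $E$ is stable.
\item If $D\neq\Pi$ is a smooth hypersurface of degree at most $e$, then $E_{|D}$ is not semi-stable.
\item If $n=2$ and $D$ is a smooth curve of degree $r$ meeting $\Pi$ in distinct points $p_1,\ldots,p_r$, then $E_{|D}\simeq\bigoplus_i\Oc_D(-p_i)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F\subset E$ be a saturated subsheaf of rank $s$, with $0<s<r$. Suppose that $\deg F\geq0$. Then $\det F$ is trivial and the map $\det F\to\bigwedge^sU\otimes\Oc$ is constant. So $F\subset U'\otimes\Oc$ for a subspace $U'$ of dimension $s$. Both sheaves are reflexive of degree zero, hence they are equal. This contradicts $H^0(E)=0$. Therefore $\mu(F)\leq-1/s<-1/r$, which proves (1).

For $D\neq\Pi$, the bundle $E_{|D}$ is the kernel of $U\otimes\Oc_D\to\Oc_{\Pi\cap D}(e)$. If $\deg D\leq e$, some non-zero element of $U$ vanishes on $\Pi\cap D$. So $E_{|D}$ has a non-zero section, although its degree is negative. This proves (2). In the situation of (3), evaluation at $p_1,\ldots,p_r$ is an isomorphism $U\to k^r$, and this gives the splitting.
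\end{proof}

\begin{remark}
In rank two, the bound $r+2$ of Theorem~\ref{theo:stable} is optimal. As noted in \cite{BK}, a stable bundle of rank two on $\PP^2$ with $c_1=0$ is never stable on a smooth cubic, by Atiyah's classification \cite{At}. For $r\geq3$, we do not know whether $r+1$ is enough.
\end{remark}

\begin{remark}
Let $\rho(n,m)$ be the smallest rank of a semi-stable sheaf, on some $n$-dimensional pair $(X,|H|)$, whose restriction to a general member of $|mH|$ is not semi-stable. Theorem~\ref{theo:semistable} and Proposition~\ref{prop:example} give
$$m+n-1\;\leq\;\rho(n,m)\;\leq\;\binom{m+n-1}{n-1}.$$
The two sides agree when $n=2$ or $m=1$. We have not determined $\rho(n,m)$ in the other cases.
\end{remark}

\end{document}
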